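\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem*{Remark}{Remark}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\V{{\mathcal V}}
\def\D{{\mathcal D}}
\def\po{\partial}
\def\ov{\overline}
\def\ve{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\title{Smooth boundaries of Levi-flat hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction and main results}

A real hypersurface of $\C^n$ is Levi-flat if it is foliated by complex
hypersurfaces. The Levi-flat Plateau problem asks which compact submanifolds
$S$ of real codimension two bound such a hypersurface. For two-spheres in a
strictly pseudoconvex boundary in $\C^2$, Bedford and Gaveau \cite{BG} treated
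the case of two elliptic complex points, and Bedford and Klingenberg \cite{BK}
and Kruzhilin \cite{Kr} allowed hyperbolic points as well. For $n\ge3$ the
leaves of a solution cut a singular foliation on $S$, so that $S$ must satisfy
an integrability condition called nonminimality. The first global result in
these dimensions is due to Dolbeault, Tomassini and Zaitsev:

\begin{Theorem}[\cite{DTZ}]\label{T:DTZ}
Let $S\subset\C^n$, $n\ge3$, be a compact connected smooth submanifold of
codimension two, nonminimal at its CR points and containing no complex
submanifold of dimension $n-2$. Suppose that $S$ has complex points and that
they are all flat and elliptic. Then $S$ is a topological sphere with two
complex points, and it is the projection of the boundary, in the sense of
currents, of a possibly singular Levi-flat subvariety of $\R\times\C^n$.
\end{Theorem}

In a strictly pseudoconvex boundary, Fang, Huang, Yin and Zhou obtained a
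smooth solution:

\begin{Theorem}[\cite{FHYZ}]\label{T:FHYZ}
Let $S$ be a compact connected smooth submanifold of codimension two in $\C^n$,
$n\ge3$, contained in the boundary of a smoothly bounded strictly pseudoconvex
domain. Suppose that $S$ is nonminimal at its CR points and has exactly two
complex points, both elliptic. Then $S$ bounds a Levi-flat hypersurface which
is smooth up to the boundary.
\end{Theorem}

In these theorems the complex points are centers of the foliation of $S$. Reeb
stability forces all the leaves to be spheres, and each of them bounds a
variety by the theorem of Harvey and Lawson \cite{HL}. Dolbeault \cite{Do}
extended Theorem~\ref{T:DTZ} to certain models with special hyperbolic points.
Lebl, Noell and Ravisankar \cite{LNR2} solved the problem for real analytic CR
images of boundaries of domains in $\C^{n-1}\times\R$. In all these cases the
leaves of $S$ are closed. In general they may be dense, and then the theorem of
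Harvey and Lawson does not apply. Here we solve the problem for smooth $S$ in a
strictly pseudoconvex boundary in $\C^n$, $n\ge4$, with no hypothesis on the
leaves, on the topology of $S$, or on the type of its finitely many complex
points.

We now fix the setting. Smooth means $C^\infty$. Let $\Omega=\{\rho<0\}$ be a
bounded domain in $\C^n$, where $\rho$ is smooth and strictly plurisubharmonic
near $\ov\Omega$ and $d\rho\neq0$ on $\po\Omega$. Let $S\subset\po\Omega$ be a
closed smooth submanifold of real dimension $2n-2$, and put
$T^c_qS=T_qS\cap iT_qS$. A point $q\in S$ is a {\it complex point} if
$T^c_qS=T_qS$, and a {\it CR point} otherwise. The set of complex points is
denoted by $\Sigma$. We say that $S$ is {\it nonminimal} at a CR point $q$ if
some submanifold $Y\subset S$ of positive codimension passes through $q$ and
satisfies $T^c_yS\subset T_yY$ for all $y\in Y$.

\begin{Definition}\label{D:chart}
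A closed subset $M$ of an open set of $\C^n$ is a {\it Levi-flat hypersurface
with isolated singularities} if every $a\in M$ has a {\it chart}. By this we
mean a neighborhood $N$ of $a$, an open interval $I\ni0$ and a smooth function
$F\colon N\times I\to\C$, holomorphic in $z\in N$ and vanishing at $(a,0)$,
such that:
\begin{itemize}
\item[(i)] $\Re\po_tF>0$, and $\Re F(z,\cdot)$ has a zero $\tau(z)\in I$ for
every $z\in N$;
\item[(ii)] $M\cap N$ is the union of the sets $X_t=\{F(\cdot,t)=0\}$,
$t\in I$;
\item[(iii)] $d_zF\ne0$ on $\{F=0\}$, except possibly at $(a,0)$.
\end{itemize}
The point $a$ is {\it singular} if $d_zF(a,0)=0$.
\end{Definition}

\noindent The $X_t$ are the levels of the smooth function $\tau$ on $M\cap N$,
so they are disjoint. Moreover $M\cap N$ is the zero set of
$\Im F(z,\tau(z))$, whose differential at points of $M$ is a positive multiple
of $\Im(d_zF/\po_tF)$. Hence $M$ is a smooth embedded Levi-flat hypersurface
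away from a discrete set. Conversely, every smooth Levi-flat hypersurface has
such charts. The model singularity is $\{\Im f=0\}$, where $f$ is holomorphic
with an isolated critical point and $F=t-f$.

\begin{Definition}
Let $U$ be relatively open in $\ov\Omega\setminus\Sigma$. A {\it filling over
$U$} is a closed subset $M$ of $U$ such that $M\cap\po\Omega=S\cap U$, the set
$M\cap\Omega$ is a Levi-flat hypersurface with isolated singularities, and near
each point of $S\cap U$ the set $M$ is a smooth hypersurface with boundary $S$.
A {\it filling of $S$} is a filling over $\ov\Omega\setminus\Sigma$.
\end{Definition}

\begin{Theorem}\label{T:main}
Let $n\ge4$ and let $S\subset\po\Omega$ have finitely many complex points. Then
$S$ has a filling $M$ if and only if it is nonminimal at every CR point. In
this case:

{\rm (i)} the filling is unique;

{\rm (ii)} it has only finitely many singular points;

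{\rm (iii)} $M\cup\Sigma$ is compact, and near each complex point it is a
Lipschitz graph with boundary $S$.
\end{Theorem}

Both dense leaves and singular points occur. Let
$\Omega=\{\sum(\log|z_j|)^2<1\}$, and let $a_1,\dots,a_n\in\R$ be linearly
independent over $\mathbb Q$. The equation $\sum a_j\log|z_j|=0$ cuts on
$\po\Omega$ a manifold $S$ without complex points, all of whose leaves are
dense. Next let $\Omega$ be the unit ball and $f=\sum a_jz_j^2$ with
$a_1>\dots>a_n>0$. Then $S=\po\Omega\cap\{\Im f=0\}$ has $4n$ complex points,
and its filling is the cone $\{\Im f=0\}$, which is singular at the origin.

Theorem~\ref{T:main} does not contain Theorems \ref{T:DTZ} and \ref{T:FHYZ}.
The first needs no pseudoconvexity, the second gives smoothness at the elliptic
points, and both allow $n=3$. We do not settle the case $n=3$; the remark at
the end of the paper shows what it would involve.

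The plan of the proof has a parallel in the work of Camacho and Sc\'ardua on
foliations with Morse singularities \cite{CS}. They let the leaves around a
center spread into an open basin and then work at its frontier. There they show
that the leaf is closed and has no holonomy, so that a first integral can be
carried across it (see the proofs of their Proposition 1 and Lemma 3). In our
proof $\po\Omega$ plays a role like that of the center.
Our basin is the region in which the filling has already been constructed.
Proposition~\ref{P:closed} shows that its leaves, however recurrent, are closed
on a scale which does not shrink at the frontier. In Proposition~\ref{P:cross}
this removes the holonomy, and Reeb stability gives a local first integral that
takes the filling across the frontier.

The main new step is Proposition~\ref{P:closed}. In it we apply Rothstein's
extension theorem to the set of pairs of nearby points of a leaf, rather than
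to the leaf itself. Sweeping a domain by Hartogs figures is classical, and Lins
Neto \cite{LN} used it for real analytic Levi-flat hypersurfaces. The use of
the diagonal in a product was suggested by the connectedness theorem of Fulton
and Hansen \cite{FH}.

\section{Preliminaries}

From now on $n\ge4$ and $\Sigma$ is finite. For $\zeta\in\C^m$ we write
$\|\zeta\|=\max|\zeta_j|$. We shall use the following known results. In (B) and
(C), $\Delta=\{\|\zeta\|<r\}$ and $A=\{r'<\|\zeta\|<r\}$ are subsets of $\C^m$.

\begin{itemize}
\item[(A)] {\it Lewy extension with a parameter} (\cite{HT}, see
\cite[Theorem 1.1]{LNR1}). Let $R\subset\C^m\times\R$, $m\ge2$, be a smooth
hypersurface which meets the sets $\C^m\times\{t\}$ transversally in strictly
pseudoconvex hypersurfaces. A smooth CR function on $R$ extends locally to the
pseudoconvex side, smoothly up to $R$ and holomorphically for each $t$.

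\item[(B)] {\it Rothstein's theorem} (\cite{Ro}, see \cite[Chapter 2]{Si1}).
Let $D\subset\C^k$ be a domain and $D'\subset D$ a nonempty open set. Let $V$
be an analytic subset of $(A\times D)\cup(\Delta\times D')$ of pure dimension
$d\ge k+1$. Then some analytic subset of $\Delta\times D$ of pure dimension $d$
coincides with $V$ in $A\times D$.

\item[(C)] If $m\ge3$ and $D$ is a disc, then $H^1(A\times D,\mathcal O)=0$
(\cite{Fr}).

\item[(D)] {\it \L ojasiewicz's inequality} (\cite{Lo}). If $f$ is holomorphic
and $f(a)=0$, then $|df|\ge c|f|^\theta$ near $a$, for some $c>0$ and
$\theta<1$.
\end{itemize}

We also glue in the usual way. Suppose that local solutions of a local problem
are given near the points of a closed subset $\Gamma$ of a metric space, and
that any two agree near each point of $\Gamma$ at which both are defined. After
shrinking their domains, they define a solution in a neighborhood of $\Gamma$.

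If $\varphi$ is smooth and strictly plurisubharmonic near $a$, its {\it Levi
polynomial} at $a$ is the holomorphic polynomial $h$ of degree at most two with
$h(a)=0$ such that $\varphi=\varphi(a)+\Re h+L(z-a)+o(|z-a|^2)$, where $L$ is
the Levi form. Thus for some $\kappa>0$
\begin{equation}\label{E:levi}
\varphi(z)\ge\varphi(a)+\Re h(z)+\kappa|z-a|^2\quad\text{near }a .
\end{equation}
We often use that $\varphi$ has no local maximum on an analytic set of positive
dimension.

We begin with the local situation at a CR point (compare \cite[\S2.1]{DTZ}).

\begin{Lemma}\label{L:collar}
There is a filling near a CR point $q$ if and only if $S$ is nonminimal at all
points near $q$. Any two fillings coincide near $q$.
\end{Lemma}

\begin{proof}
Put $E=T^cS+[T^cS,T^cS]$. If $v$ is a nonvanishing section of $T^cS$, then
$[v,iv]\notin T^c\po\Omega$ by strict pseudoconvexity. So $E$ has rank at least
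$2n-3$ and is not contained in $T^c\po\Omega$. If $S$ is nonminimal near $q$,
then $E$ has rank $2n-3$ and has an integral hypersurface through each point.
It therefore defines a foliation, given near $q$ by a submersion
$t\colon S\to\R$. The leaves are strictly pseudoconvex, since their Levi form
is a restriction of that of $\po\Omega$.

The complex span $\Pi_q$ of $E_q$ is a complex hyperplane, different from
$T^c_q\po\Omega$ and from $T_qS$. Take affine coordinates
$(\zeta,w)\in\C^{n-1}\times\C$ with $\Pi_q=\{w=0\}$. The map $(\zeta,t)$ embeds
a neighborhood of $q$ in $S$ as a hypersurface $R$ as in (A), on which $w$ is a
CR function. Let $G(\zeta,t)$ be its extension. The map
$(\zeta,t)\mapsto(\zeta,G(\zeta,t))$ is an embedding near $q$, because the
image of its differential contains $\Pi_q$ and $T_qS$. The function
$\rho(\zeta,G(\zeta,t))$ vanishes on $R$, has nonzero differential in $\zeta$,
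and is strictly plurisubharmonic in $\zeta$. Hence it is negative on the
pseudoconvex side, and the image is a filling near $q$.

Conversely, let $M$ be a filling near $q$. Its Levi foliation is smooth up to
$S$, and is transverse to $S$ because $T_qS$ is not complex. The trace on $S$
is a foliation of codimension one whose tangent bundle contains $T^cS$. So $S$
is nonminimal and the trace is tangent to $E$. The leaves of $M$ are then
graphs of holomorphic functions over one side of the slices of $R$. This is the
pseudoconvex side, because $\rho\le0$ on $M$. These functions have the same
boundary values as $G(\cdot,t)$, so they are equal to them.
\end{proof}

For the rest of this section $S$ is nonminimal at every CR point. By
Lemma~\ref{L:collar} and gluing, there is a filling $C$ without singular points
over a neighborhood of $\po\Omega\setminus\Sigma$. We call it the {\it collar}.

Let $M$ be a Levi-flat hypersurface with isolated singularities. In a chart,
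the hypersurfaces $X_t$ are locally irreducible, since their singularities are
isolated and $n\ge3$. The function $\tau$ is locally constant on any complex
hypersurface contained in $M$. Hence through each point of $M$ there passes
exactly one germ of complex hypersurface contained in $M$. These germs define a
finer topology on $M$, which makes it a locally irreducible complex space of
dimension $n-1$. Its connected components are the {\it leaves} of $M$. They are
irreducible, so the identity principle holds on them.

\begin{Lemma}\label{L:leaves}
The closure in $M$ of a union of leaves is a union of leaves. If $M_1$ and
$M_2$ are Levi-flat hypersurfaces with isolated singularities in the same open
set, then the closure of $M_1\setminus M_2$ is a union of leaves of $M_1$.
\end{Lemma}

\begin{proof}
Let $Y$ be a union of leaves and let $x_k\in Y$ tend to $a\in M$. In a chart at
$a$ we have $x_k\in X_{t_k}$ with $t_k\to0$. Choose a polydisc about $a$ in
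which the $X_t$, for small $t$, are branched covers of bounded degree of a
polydisc of $\C^{n-1}$. The irreducible component of $X_{t_k}$ through $x_k$
lies in $Y$, and is the zero set of a monic polynomial in the last variable
with bounded holomorphic coefficients. A subsequence of these polynomials
converges. The limit defines a hypersurface through $a$ contained in
$X_0\cap\ov Y$, so $\ov Y$ contains the germ of $X_0$ at $a$. Thus $\ov Y$
meets each leaf in an open and closed set.

If an irreducible piece of a leaf of $M_1$ lies in a chart $F$ of $M_2$ and has
an open part in $M_2$, then some $F(\cdot,t)$ vanishes on that part, hence on
the whole piece. So a leaf of $M_1$ is either contained in $M_2$ or meets it in
a nowhere dense set. The second statement now follows from the first.
\end{proof}

Next we choose the function whose levels will be the frontiers of the basin.

\begin{Lemma}\label{L:psi}
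There is a smooth strictly plurisubharmonic function $\psi$ without critical
points, defined near $\ov\Omega\setminus\Sigma$, such that $\psi(z)\to-\infty$
as $z\in\ov\Omega$ tends to $\Sigma$.
\end{Lemma}

\begin{proof}
Let $h_p$ be the Levi polynomial of $\rho$ at $p\in\Sigma$. Choose
$b\notin\ov\Omega$ such that $\po|z-b|^2\wedge dh_p\ne0$ at each $p\in\Sigma$.
Take disjoint balls about the points $p$ in which this still holds, and in
which $h_p$ has no zero on $\ov\Omega\setminus\{p\}$; this is possible by
\eqref{E:levi}. Let $\chi_p$ be cut-off functions supported in these balls and
equal to $1$ near $p$. Put
$$\psi=K|z-b|^2+\sum_{p\in\Sigma}\chi_p\log|h_p| .$$
Where $\chi_p=1$, the term $\log|h_p|$ is pluriharmonic and $\po\log|h_p|$ is a
multiple of $dh_p$. So there $\psi$ has the required properties for all $K>0$.
On the rest of $\ov\Omega$ it has them for large $K$.
\end{proof}

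Sets such as $\{\psi>c\}$ will be taken in $\ov\Omega\setminus\Sigma$. Note
that $\{\psi\ge c\}$ is compact. The following form of the maximum principle
will be used several times.

\begin{Lemma}\label{L:max}
Let $a\in\ov\Omega$, and let $\varphi=\rho$, or $\varphi=\psi$ and
$a\notin\Sigma$. Every neighborhood $N$ of $a$ in $\C^n$ contains a
neighborhood $N'$ of $a$ with the following property. Let
$Y\subset N\cap\Omega$ be a set such that, for every $x\in Y$,
\begin{itemize}
\item[\rm(i)] $Y\cap\{\psi\ge\psi(x)\}$ is closed in $N$;
\item[\rm(ii)] $Y$ contains a germ of analytic set at $x$ of dimension at least
two.
\end{itemize}
If $\varphi\le\varphi(a)$ on $Y$, then $Y\cap N'=\emptyset$.
\end{Lemma}

\begin{proof}
Let \eqref{E:levi} hold on a closed ball $Q\subset N$ of center $a$ and radius
$r$. Put $N'=\{|z-a|<r,\ |h|<\kappa r^2\}$, and suppose that $x\in Y\cap N'$.
On the compact set $Y\cap Q\cap\{h=h(x)\}\cap\{\psi\ge\psi(x)\}$ the function
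$\psi$ attains its maximum at some point $y$. By (ii), $Y\cap\{h=h(x)\}$
contains an analytic germ of positive dimension at $y$. Hence $y\in\po Q$, and
$\varphi(y)\ge\varphi(a)+\Re h(x)+\kappa r^2>\varphi(a)$, a contradiction.
\end{proof}

\begin{Lemma}\label{L:unique}
Let $c\in\R$.
\begin{itemize}
\item[\rm(i)] If $M$ is a filling over $\{\psi>c\}$, then each
$a\in\po\Omega\setminus\Sigma$ has a neighborhood in which
$M=C\cap\{\psi>c\}$.
\item[\rm(ii)] There is at most one filling over $\{\psi>c\}$.
\item[\rm(iii)] Let $\psi(a)=c$. Two fillings defined near $a$ which coincide
in $\{\psi>c\}$ coincide near $a$.
\end{itemize}
\end{Lemma}

\begin{proof}
In each case we compare two fillings over a common domain. Let $Y$ be the
closure, in that domain, of their symmetric difference. By Lemma~\ref{L:collar}
it does not meet $\po\Omega$. By Lemma~\ref{L:leaves} it contains a germ of
complex hypersurface at each of its points. For (i) apply Lemma~\ref{L:max}
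with $\varphi=\rho$, and for (iii) with $\varphi=\psi$. In (ii), if $Y$ were
nonempty, $\psi$ would attain a maximum on it.
\end{proof}

Let $a\in\Omega$ and $s=\psi(a)$. Since $d\psi(a)\ne0$, there are holomorphic
coordinates $(\zeta,w)\in\C^{n-1}\times\C$ centered at $a$ in which $w$ is the
Levi polynomial of $\psi$ and $\psi\ge s+\Re w+\kappa\|\zeta\|^2$. For small
$r$ and $\delta=\kappa r^2/8$, we call $P=\{\|\zeta\|<r,\ |w|<\delta\}$ an
{\it adapted polydisc} at $a$. Its closed shell
$\{r/2\le\|\zeta\|\le r,\ |w|\le\delta\}$ and the set $P\cap\{\Re w>0\}$ both
lie in $\{\psi>s\}$. We write $P^+=P\cap\{\psi>s\}$.

\begin{Lemma}\label{L:shell}
Let $P=\{\|\zeta\|<r,\ |w|<\delta\}$ be any small polydisc in these
coordinates, and let $B$ be a ball in $\C^k$, $k\ge0$. Let $V$ be an
irreducible analytic subset of $P\times B$, or of $P^+\times B$, of dimension
at least $k+2$. If $(\zeta_0,w_0,u_0)\in V$ and $\|\zeta_0\|\le r'<r$, then $V$
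contains a point $(\zeta,w_0,u_0)$ with $\|\zeta\|=r'$.
\end{Lemma}

\begin{proof}
The slice $V\cap\{w=w_0,\ u=u_0\}$ has positive dimension at each of its
points. Its part where $\|\zeta\|\le r'$ and $\psi\ge\psi(\zeta_0,w_0)$ is
compact. The maximum of $\psi$ on this part is attained where $\|\zeta\|=r'$.
\end{proof}

We come to the main step. Note that the number $\ve$ below does not depend on
the distance from $U$ to the frontier $\{\psi=c\}$.

\begin{Proposition}\label{P:closed}
Let $M$ be a filling over $\{\psi>c\}$. For every small $\eta>0$ there is
$\ve>0$ with the following property. If $U$ is an open subset of
$O=\{\rho<-\eta,\ \psi>c\}$ of diameter less than $\ve$, then every leaf of
$M\cap U$ is a closed analytic hypersurface of $U$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{L:unique}(i), for small $\eta$ the collar is defined near
$T=\{\rho\ge-3\eta,\ \psi\ge c\}$, and $M=C$ in $T\cap\{\psi>c\}$. The set
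$K=C\cap T\cap\{\rho\le-\eta\}$ is a compact subset of $C\cap\Omega$. Cover it
by finitely many charts of $C$ in which the $X_t$ are graphs with bounded first
and second derivatives. Choose $\ve$ so small that each ball of radius $2\ve$
centered on $K$ lies in one of these charts, and that each ball of radius $\ve$
contained in one of them and centered on some $X_t$ meets $X_t$ in a connected
set. For $x\in K$, let $Q_x$ be the piece of leaf through $x$ cut out in this
way by the ball of center $x$ and radius $\ve$. It does not depend on the
chart.

Let $B=\{u\in\C^n:|u|<\ve\}$. Give $M$ its leaf topology. For an open set
$N\subset O$, a {\it divisor over $N$} will mean an analytic subset of
$(M\cap N)\times B$ which is empty or of pure dimension $2n-2$. For example,
$$\D=\{(x,u): x+u\in Q_x\}$$
is a divisor over $O\cap\{\rho>-3\eta\}$. Indeed, on $X_t\times B$ it is given
locally by $F(x+u,t)=0$.

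\medskip\noindent{\it Claim. There is a divisor $\V$ over $O$ which equals $\D$
over $O\cap\{\rho>-2\eta\}$.}\medskip

We first note a uniqueness property. Let $N\subset O$ be a small neighborhood
of $a\in M\cap O$ contained in a chart, let $\varphi$ be $\rho$ or $\psi$, and
let $N'$ be given by Lemma~\ref{L:max}. Let $s_0\ge-\infty$.
\begin{itemize}
\item[$(*)$] Two divisors over $N\cap\{\psi>s_0\}$ which agree over
$\{\varphi>\varphi(a)\}$ agree over $N'\cap\{\psi>s_0\}$.
\end{itemize}
To see this, fix $t$ and restrict both divisors to $X_t\times B$. An
irreducible component of one which is not contained in the other has no point
over $\{\varphi>\varphi(a)\}$. Its slices $u=\mathrm{const}$ are closed in
$N\cap\{\psi>s_0\}$ and have dimension at least $n-2\ge2$ at each point. By
Lemma~\ref{L:max} they miss $N'$. This proves $(*)$.

Consider the pairs $(s,\V)$, where $s\ge c$ and $\V$ is a divisor over
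$O\cap\{\psi>s\}$ equal to $\D$ where $\rho>-2\eta$. Such pairs exist for large
$s$, and by Zorn's lemma there is one which cannot be extended. Suppose that it
has $s>c$. We extend $\V$ over a neighborhood in $\C^n$ of each point $a$ of
the compact set $\Gamma=M\cap\{\psi=s,\ \rho\le-\eta\}$.

If $\rho(a)>-2\eta$, we extend $\V$ by $\D$. If $\rho(a)=-2\eta$, then $(*)$
with $\varphi=\rho$ and $s_0=s$ shows that $\V=\D$ near $a$, and again we
extend by $\D$.

If $\rho(a)<-2\eta$, take an adapted polydisc $P\subset O\cap\{\rho<-2\eta\}$
at $a$, contained in a chart $F$. For each $t$, the part $\V_t$ of $\V$ over
$X_t\cap P^+$ is an analytic subset of $P^+\times B$ of pure dimension $2n-2$.
Apply (B) with
$$D=\{|w|<\delta\}\times B,\qquad D'=D\cap\{\Re w>0\},\qquad k=n+1 .$$
The hypothesis $2n-2\ge k+1$ holds because $n\ge4$. We obtain an analytic set
$\widetilde\V_t\subset P\times B$ of pure dimension $2n-2$ which equals $\V_t$
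over the shell $P\cap\{\|\zeta\|>r/2\}$. By Lemma~\ref{L:shell}, every
irreducible component of $\widetilde\V_t$, of
$\widetilde\V_t\cap(P^+\times B)$ and of $\V_t$ has points over the shell.
Hence $F(\cdot,t)$ vanishes on $\widetilde\V_t$, and $\widetilde\V_t=\V_t$ over
$P^+$. The sets $X_t\cap P$ are disjoint and open in the leaf topology, and $P$
does not depend on $t$. So the $\widetilde\V_t$ form a divisor over $P$ which
extends $\V$.

By $(*)$ with $\varphi=\psi$ and $s_0=-\infty$, these local extensions agree
near each point of $\Gamma\cap O$. Near the other points of $\Gamma$ they are
all equal to $\D$. Gluing them, we extend $\V$ over $O\cap\{\psi>s'\}$ for some
$s'<s$, still equal to $\D$ where $\rho>-2\eta$. This contradiction proves the
Claim.

\medskip
Let $\Lambda$ be a leaf of $M\cap O$. It meets $\{\rho>-2\eta\}$. Otherwise
$\psi$ would attain a maximum on the closure of $\Lambda$ in $O$, which is a
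union of leaves by Lemma~\ref{L:leaves}. Let $\mathcal B$ be the connected
component of
$$\{(x,y)\in\Lambda\times\Lambda:|x-y|<\ve\}$$
which contains the diagonal. It is an irreducible complex space. The condition
$(x,y-x)\in\V$ defines an analytic subset of $\mathcal B$. By the definition of
$\D$, this subset contains a neighborhood of $(x,x)$ whenever
$\rho(x)>-2\eta$. Hence the condition holds on all of $\mathcal B$.

Now let $V$ be a leaf of $M\cap U$, contained in $\Lambda$. Then $V\times V$ is
connected and $U$ has diameter less than $\ve$, so
$V\times V\subset\mathcal B$. Since $\dim\V<\dim(V\times B)$, there is $x\in V$
such that $\{x\}\times B\not\subset\V$. Therefore $V$ is contained in
$$Y=\{y\in U:(x,y-x)\in\V\},$$
which is a nowhere dense analytic subset of $U$. In a chart $N\subset U$, the
set $V\cap N$ is a union of irreducible components of the $X_t$. Each of them
has dimension $n-1$, so it is an irreducible component of $Y\cap N$. A union of
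irreducible components of an analytic set is analytic, and the proposition
follows.
\end{proof}

We can now cross the frontier.

\begin{Proposition}\label{P:cross}
Let $M$ be a filling over $\{\psi>c\}$, and let $p\in\Omega$ with $\psi(p)=c$.
Then there is a filling near $p$ which coincides with $M$ in $\{\psi>c\}$.
\end{Proposition}

\begin{proof}
If $p\notin\ov M$ the empty set will do, so let $p\in\ov M$. Take $\eta$ and
$\ve$ as in Proposition~\ref{P:closed}, with $\rho(p)<-\eta$. Take an adapted
polydisc $\{\|\zeta\|<r,\ |w|<\delta\}\subset\{\rho<-\eta\}$ at $p$, of
diameter less than $\ve$. Its closed shell contains only finitely many singular
points of $M$. So we can choose $r/2<r_1<r_2<r_3<r_4<r$ such that
$$H_1=\{r_1<\|\zeta\|<r_4,\ |w|<\delta\}$$
contains none. Put
$$P=\{\|\zeta\|<r_3,\ |w|<\delta/2\},\qquad H=P\cap\{\|\zeta\|>r_2\}.$$
By Proposition~\ref{P:closed}, the leaves of $M\cap H_1$ and of $M\cap P^+$ are
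closed analytic hypersurfaces of $H_1$ and of $P^+$ respectively. By
Lemma~\ref{L:shell}:
\begin{itemize}
\item[$(**)$] Every irreducible analytic subset of $P$ or of $P^+$ of dimension
at least two meets $H$.
\end{itemize}

{\it A first integral in the shell.} The smooth closed hypersurface $M\cap H_1$
is two-sided, because $H_1$ is simply connected. Its foliation is therefore
transversely orientable. It has no holonomy. Indeed, a nontrivial increasing
holonomy map, or its inverse, has an infinite orbit which converges inside a
small transversal. This orbit lies on one leaf, whereas a closed analytic leaf
meets a transversal in a discrete set.

Let $W$ be a leaf of $M\cap H_1$ which meets $H$. The set $K=W\cap\ov H$ is
compact. By Reeb stability for compact parts of a leaf without holonomy
\cite{CLN}, a neighborhood of $K$ in $M\cap H_1$ carries a smooth submersion
$\sigma$ to $\R$, constant on plaques, whose zero set is the trace of $W$. Let
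$N_0$ be a relatively compact neighborhood of $K$ in the domain of $\sigma$.
Then $\sigma$ has no zero on the compact set $\po N_0\cap\ov H$. So for $t$ in
a small interval $I\ni0$, the sets
$$W_t=\sigma^{-1}(t)\cap N_0\cap H$$
are closed complex hypersurfaces of $H$, and $W_0=W\cap H$.

{\it An equation for the family.} Shrinking $I$, we find a finite open cover
$(U_i)$ of $H$ and smooth functions $f_i$ on $U_i\times I$, holomorphic in $z$,
such that $W_t\cap U_i=\{f_i(\cdot,t)=0\}$, with $d_zf_i\neq0$ and
$\po_tf_i\ne0$ on the zero set. Indeed, near a point of $K$ we write the
plaques as graphs, and away from $K$ we take $f_i=1$. The quotients $f_i/f_j$
are smooth, holomorphic in $z$ and nowhere zero.

The set $H$ has the homotopy type of $S^{2n-3}$, and $H^1(H,\mathcal O)=0$ by
(C). Hence $H^1(H,\mathcal O^*)=0$. After multiplying the $f_i$ by holomorphic
units, we may assume that $f_i/f_j=1$ for $t=0$. The logarithms
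$c_{ij}=\log(f_i/f_j)$ which vanish for $t=0$ form a smooth curve in the
Fr\'echet space of holomorphic $1$-cocycles of the cover. The coboundary map
onto this space is surjective, again by (C). Smooth curves lift under
surjections of Fr\'echet spaces \cite[Chapters 43, 44 and 50]{Tr}. Thus
$c_{ij}=b_j-b_i$, with $b_i$ smooth and holomorphic in $z$, and the functions
$f_ie^{b_i}$ glue to a function $F$ on $H\times I$. By Hartogs' theorem $F$
extends holomorphically in $z$ to $P\times I$. The extension is smooth, by
Cauchy's formula in $\zeta_1$.

Put $X_t=\{z\in P:F(z,t)=0\}$, so that $X_t\cap H=W_t$. We record three
consequences of $(**)$.
\begin{itemize}
\item[(a)] $F(\cdot,t)$ is a reduced equation of $X_t$, since each component of
$X_t$ meets $H$.
\item[(b)] $\po_tF\ne0$ on $X_t$. Indeed, the set
$\{F(\cdot,t)=\po_tF(\cdot,t)=0\}$ misses $H$, and its components have
dimension at least $n-2\ge2$.
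\item[(c)] $X_t\cap P^+\subset M$. Indeed, each component of $X_t\cap P^+$ has
an open part in $W_t$, hence in a leaf of $M\cap P^+$, and this leaf is a
closed analytic set.
\end{itemize}

{\it The family through $p$.} Let $x_k\in M$ tend to $p$, and let $V_k$ be the
leaf of $M\cap P^+$ through $x_k$. By Lemma~\ref{L:shell}, $V_k$ contains a
point $y_k$ with $\|\zeta(y_k)\|=(r_2+r_3)/2$ and $w(y_k)=w(x_k)$. Passing to a
subsequence, $y_k\to y\in M\cap H$. Apply the construction above to the leaf
$W$ of $M\cap H_1$ through $y$. For large $k$ we have $y_k\in W_{t_k}$, with
$t_k\to0$. Then $F(\cdot,t_k)$ vanishes on an open part of $V_k$, hence on
$V_k$. So $x_k\in X_{t_k}$, and $p\in X_0$.

The leaf $W$ does not depend on the sequence. If another sequence gives $W'$
and $X_0'$, then $X_0\cap X_0'$ contains $p$ and has dimension at least $n-2$
there. By $(**)$ it meets $H$, so $W=W'$. Fix $F$ for this leaf. We have shown
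that every sequence in $M$ tending to $p$ has a subsequence with
$x_k\in X_{t_k}$ and $t_k\to0$. Together with (c), this gives the following:
for every interval $J\subset I$ about $0$, and every sufficiently small
neighborhood $N$ of $p$,
\begin{equation}\label{E:match}
M\cap N=\{\psi>c\}\cap N\cap\bigcup_{t\in J}X_t .
\end{equation}

{\it The chart at $p$.} By (b) we may assume $\po_tF(p,0)=1$. Then condition
(i) of Definition~\ref{D:chart} holds for small $J$ and for $N$ small with
respect to $J$. It remains to check (iii). Put $f=F(\cdot,0)$. By (a), the set
$Z=\{f=0,\ df=0\}$ is the singular set of $X_0$. By (c), $Z\cap P^+$ consists
of singular points of $M$, so it is discrete. A curve in $Z$ through $p$ would
enter $P^+$, since $\psi$ has no local maximum on it. Hence $Z\subset\{p\}$
near $p$.

Suppose now that $F(z,t)=0$ and $d_zF(z,t)=0$, with $(z,t)$ close to $(p,0)$.
Then $|f(z)|\ge|t|/2$ and $|df(z)|\le\mathrm{const}\,|t|$. By (D) this forces
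$t=0$, and so $z=p$. Thus $N\cap\bigcup_{t\in J}X_t$ is a Levi-flat
hypersurface with isolated singularities in $N$, and it extends $M$ by
\eqref{E:match}.
\end{proof}

Finally we describe a filling near a complex point.

\begin{Proposition}\label{P:complex}
Let $M$ be a filling of $S$ and let $p\in\Sigma$. Then $M$ has no singular
points near $p$. In suitable holomorphic coordinates $(\zeta,w)$ at $p$, with
$w=u+iv$, the manifold $S$ is a graph $w=g(\zeta)$, and $M\cup\{p\}$ is the
graph of a Lipschitz function $v=f(\zeta,u)$ over $\{u\le\Re g(\zeta)\}$.
\end{Proposition}

\begin{proof}
Take for $w$ the Levi polynomial of $\rho$ at $p$. Then $T_pS=\{w=0\}$, so $S$
is a graph $w=g(\zeta)$ with $g(0)=0$ and $dg(0)=0$. From $\rho|_S=0$ we get
$\Re g=-L(\zeta)+o(|\zeta|^2)$, with $L$ Hermitian and positive definite. Hence
there is $K>0$ such that, near $0$ and for all $e\in\C^{n-1}\setminus\{0\}$,
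\begin{equation}\label{E:sector}
|\Im g_{e\bar e}|<K\,|\Re g_{e\bar e}|,\qquad\text{where }
g_{e\bar e}=\sum g_{\zeta_j\bar\zeta_k}e_j\bar e_k .
\end{equation}

In a chart of $M$ write $\lambda=d_zF/\po_tF=\lambda'\cdot d\zeta+\lambda''dw$.
This covector is holomorphic along the leaves and vanishes at singular points.
At the other points $TM=\ker\Im\lambda$, so $\lambda$ is independent of the
chart up to a nonzero real factor. We claim that near $p$
\begin{equation}\label{E:ineq}
|\lambda'|<|\lambda''|\quad\text{and}\quad|\Im\lambda''|<K|\Re\lambda''| .
\end{equation}

We first check this at the CR points $q\in S$ close to $p$. The hyperplane
$\Pi_q$ of Lemma~\ref{L:collar} has a unitary basis in $T_qS$: take a basis of
$T^c_qS$ and a unit vector of $E_q$ orthogonal to it. So $\Pi_q$ tends to
$\{w=0\}$ as $q\to p$. Therefore, near $q$, the leaves of $M$ are graphs
$w=G(\zeta,t)$, with $G$ smooth up to $S$, and we may take
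$\lambda=(d_\zeta G-dw)/\po_tG$. The first inequality follows. On $S$ we have
$g(\zeta)=G(\zeta,\sigma(\zeta))$, where $\sigma$ is the real function induced
by $t$. Thus $\bar\po g=\po_tG\,\bar\po\sigma$. Choose $e\neq0$ with
$\po\sigma(e)=0$ at $q$. Differentiating once more gives
$g_{e\bar e}=\po_tG\cdot\sigma_{e\bar e}$ at $q$, and $\sigma_{e\bar e}$ is
real. Since $\lambda''=-1/\po_tG$, the second inequality follows from
\eqref{E:sector}.

Let $N$ be a small neighborhood of $p$, and let $Y$ be the set of points of
$M\cap N\cap\Omega$ at which \eqref{E:ineq} fails. By what we have just proved,
$Y$ is closed in $N\setminus\{p\}$, so it satisfies (i) of Lemma~\ref{L:max}.
If the first inequality fails at $x$, then $\lambda''=\lambda'\cdot e$ at $x$
for some $e$ with $|e|\le1$. This equation defines, in the leaf of $x$, an
analytic germ contained in $Y$. If the second inequality fails at $x$, the
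equation $\lambda''=\lambda''(x)$ does the same. These germs have dimension at
least $n-2\ge2$. Lemma~\ref{L:max} with $\varphi=\rho$ now proves
\eqref{E:ineq}.

Thus near $p$ the hypersurface $M$ has no singular points, and it is locally a
graph over the variables $(\zeta,u)$ with uniformly bounded gradient. It meets
each line $\zeta=\mathrm{const}$ in curves of bounded slope $dv/du$. Along
them $\rho$ increases with $u$, since $d\rho=du$ at $p$. Follow such a curve
from a point close to $p$, in the direction of increasing $u$. As $u\le0$ on
$\ov\Omega$ near $p$, it ends close to $p$. It can only end on $S$, that is, at
$(\zeta,g(\zeta))$. For $\zeta\ne0$ exactly one curve ends there, because $M$
is a manifold with boundary at that point. In the direction of decreasing $u$,
this curve continues until it leaves a fixed neighborhood of $p$. So over
$\{\zeta\ne0,\ u\le\Re g(\zeta)\}$ the set $M$ is a single graph with bounded
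gradient. This graph is Lipschitz, and near $p$ its closure is $M\cup\{p\}$.
\end{proof}

\section{Proof of the Theorem}

If $S$ has a filling, then it is nonminimal at its CR points by
Lemma~\ref{L:collar}. Suppose conversely that $S$ is nonminimal at every CR
point. Let $c$ be the infimum of the numbers $s$ for which there is a filling
over $\{\psi>s\}$. Such numbers exist, since $\{\psi>s\}$ is empty for large
$s$. By Lemma~\ref{L:unique}(ii) these fillings are restrictions of one
another. Their union is a filling $M$ over the basin $\{\psi>c\}$.

Suppose that $c>-\infty$, and let $p$ be a point of the compact frontier
$\{\psi=c\}$. If $p\in\po\Omega$, the collar extends $M$ near $p$ by
Lemma~\ref{L:unique}(i). If $p\in\Omega$, then $M$ extends near $p$ by
Proposition~\ref{P:cross}. By Lemma~\ref{L:unique}(iii) these extensions agree
near each point of the frontier. Gluing them, we obtain a filling over
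$\{\psi>c'\}$ for some $c'<c$, contrary to the choice of $c$. Hence
$c=-\infty$, and $M$ is a filling of $S$.

Uniqueness follows from Lemma~\ref{L:unique}(ii). The singular points of $M$
form a closed discrete subset of $\Omega$. They do not accumulate on
$\po\Omega\setminus\Sigma$, where $M$ coincides with the collar, nor on
$\Sigma$, by Proposition~\ref{P:complex}. So they are finite in number. The set
$M\cup\Sigma$ is closed in $\ov\Omega$, hence compact, and
Proposition~\ref{P:complex} gives the rest of (iii). \qed

\begin{Remark}
Theorem~\ref{T:main} contains the $C^\infty$ case of Siu's theorem \cite{Si2}
that $\C P^{n-1}$ has no compact Levi-flat hypersurface for $n\ge4$. Indeed,
let $M_0$ be the cone over such a hypersurface in the closed unit ball, and let
$S$ be its trace on the sphere. Then $S$ is nonminimal. It has no complex
points, being tangent to the Hopf circles. Its filling $M$ equals $M_0$:
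otherwise $|z|^2$ would attain a maximum on the closure of their symmetric
difference in $\Omega\setminus\{0\}$, which is a union of leaves. In a chart of
$M$ at $0$, the function $\tau$ is constant on each complex line of the cone.
So $M=X_0$ near $0$, which is absurd. By the same argument, the statement of
Theorem~\ref{T:main} for $n=3$ would exclude smooth Levi-flat hypersurfaces in
$\C P^2$. Our method does not reach that case, since the use of (B) in
Proposition~\ref{P:closed} requires $2n-2\ge n+2$.
\end{Remark}

\begin{thebibliography}{99}
\frenchspacing

\bibitem{BG} E. Bedford, B. Gaveau: {\it Envelopes of holomorphy of certain
2-spheres in $\C^2$}, Amer. J. Math. 105 (1983), 975--1009.

\bibitem{BK} E. Bedford, W. Klingenberg: {\it On the envelope of holomorphy of
a 2-sphere in $\C^2$}, J. Amer. Math. Soc. 4 (1991), 623--646.

\bibitem{CLN} C. Camacho, A. Lins Neto: Geometric Theory of Foliations,
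Birkh\"auser, 1985.

\bibitem{CS} C. Camacho, B. Sc\'ardua: {\it Foliations with Morse
singularities}, arXiv preprint, November 2006.

\bibitem{Do} P. Dolbeault: {\it Boundaries of Levi-flat hypersurfaces: special
hyperbolic points}, arXiv:1202.2547.

\bibitem{DTZ} P. Dolbeault, G. Tomassini, D. Zaitsev: {\it On Levi-flat
hypersurfaces with prescribed boundary}, Pure Appl. Math. Q. 6 (2010);
arXiv:0904.0481.

\bibitem{FHYZ} H. Fang, X. Huang, W. Yin, Z. Zhou: {\it Bounding smooth
Levi-flat hypersurfaces in a Stein manifold}, arXiv:2409.08470.

\bibitem{Fr} J. Frenkel: {\it Cohomologie non ab\'elienne et espaces fibr\'es},
Bull. Soc. Math. France 85 (1957), 135--220.

\bibitem{FH} W. Fulton, J. Hansen: {\it A connectedness theorem for projective
varieties, with applications to intersections and singularities of mappings},
Ann. of Math. 110 (1979), 159--166.

\bibitem{HL} R. Harvey, H. B. Lawson: {\it On boundaries of complex analytic
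varieties, I}, Ann. of Math. 102 (1975), 223--290.

\bibitem{HT} C. D. Hill, G. Taiani: {\it On the H. Lewy extension phenomenon in
higher codimension}, Proc. Amer. Math. Soc. 91 (1984), 568--572.

\bibitem{Kr} N. G. Kruzhilin: {\it Two-dimensional spheres in the boundaries of
strictly pseudoconvex domains in $\C^2$}, Math. USSR Izv. 39 (1992),
1151--1187.

\bibitem{LNR1} J. Lebl, A. Noell, S. Ravisankar: {\it On Lewy extension for
smooth hypersurfaces in $\C^n\times\R$}, arXiv:1704.08662.

\bibitem{LNR2} J. Lebl, A. Noell, S. Ravisankar: {\it On the Levi-flat Plateau
problem}, arXiv:1809.01276.

\bibitem{LN} A. Lins Neto: {\it A note on projective Levi flats and minimal
sets of algebraic foliations}, Ann. Inst. Fourier 49 (1999), 1369--1385.

\bibitem{Lo} S. \L ojasiewicz: Ensembles semi-analytiques, I.H.E.S., 1965.

\bibitem{Ro} W. Rothstein: {\it Zur Theorie der analytischen Mannigfaltigkeiten
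im Raume von $n$ komplexen Ver\"anderlichen}, Math. Ann. 129 (1955), 96--138.

\bibitem{Si1} Y.-T. Siu: Techniques of Extension of Analytic Objects, Marcel
Dekker, 1974.

\bibitem{Si2} Y.-T. Siu: {\it Nonexistence of smooth Levi-flat hypersurfaces in
complex projective spaces of dimension $\ge3$}, Ann. of Math. 151 (2000),
1217--1243.

\bibitem{Tr} F. Tr\`eves: Topological Vector Spaces, Distributions and Kernels,
Academic Press, 1967.

\end{thebibliography}

\end{document}
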